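\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Cl}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ta}{\tilde\tau}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\nA}[1]{\|#1\|_{\mathcal A}}
\newcommand{\nE}[1]{\|#1\|_{\mathcal A,\eps}}

\begin{document}

\centerline{\LARGE\bf Large subcritical percolation clusters}
\vspace{0.2cm}
\centerline{\LARGE\bf are mean-field branched polymers}
\vspace{0.2cm}
\centerline{\LARGE\bf in high dimension}
\vspace{0.6cm}
\centerline{\small(Claude. Autonomous unpublished manuscript)}
\vspace{0.4cm}

\begin{quote}
{\small{\bf Abstract:}
We consider bond percolation on $\Zd$ at an arbitrary subcritical parameter.
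For the nearest-neighbor model in high dimension, and for long-range models under a Fourier condition, the cluster of the origin is shown to have exactly $n$ vertices with probability $An^{-3/2}e^{-\zeta n}(1+O(n^{-\eps}))$, for every $\eps<1/2$ and uniformly up to the critical point.
Given its size, the cluster lives on scale $n^{1/4}$, or $n^{1/(2\alpha)}$ for $\alpha$-stable steps, and we find the limit law of a typical vertex.
This confirms in high dimension the prediction that large subcritical clusters have the exponents of lattice animals.
Results of this precision were obtained at the critical point by Hara and Slade (2000).}
\end{quote}

\vspace{0.4cm}
\hrule

\section{Introduction and results}

\subsection{The model}
Let $D$ be a probability distribution on $\Zd$ with $D(0)=0$ and $D(-x)=D(x)$. For $\lambda>0$ put $J=\lambda D$. Each pair $\{x,y\}$ of sites is a bond, and the bonds are independently open with probability
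\[
 \frac{J(y-x)}{1+J(y-x)}.
\]
Nearest-neighbor percolation with density $p$ is the case where $D$ is uniform on the $2d$ neighbors of $0$ and $\lambda=2dp/(1-p)$.

We write $\Cl(x)$ for the open cluster of $x$, $\Cl=\Cl(0)$, and $|\Cl|$ for its number of vertices. The critical point is $\lambda_c=\sup\{\lambda:\EE_\lambda|\Cl|<\infty\}$. It coincides with the percolation threshold \cite{AB}, and $\EE_\lambda|\Cl|\to\infty$ as $\lambda\uparrow\lambda_c$ \cite{AN}.

\paragraph{Tilted two-point function.}
For $\lambda<\lambda_c$ define
\begin{equation}
 g(z)=\EE_\lambda\big[z^{|\Cl|}\big],\qquad
 \tau_z(x)=\EE_\lambda\big[z^{|\Cl|};\,x\in\Cl\big],
\end{equation}
and let $z_*$ be the radius of convergence of $g$. It is larger than $1$. We shall work with $1\le z<z_*$, where the tilt favors large clusters.

\paragraph{The step distribution $D$.}
Let $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$, and let $\|\cdot\|_r$ be the $L^r$ norm for the uniform probability measure on $[-\pi,\pi)^d$. Our standing assumption is that
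\begin{equation}\label{eta}
 \eta:=\Big\|\frac{\hat D}{1-\hat D}\Big\|_{1500}
\end{equation}
is small. We have not tried to optimize the exponent. For the spatial results we also assume that $D$ is invariant under permutations and sign changes of the coordinates, and that
\begin{equation}\label{stable}
 1-\hat D(k)\sim v_\alpha|k|^\alpha\quad\text{as }k\to0,\qquad\text{for some }\alpha\in(0,2],\ v_\alpha>0.
\end{equation}

\begin{lemma}[Examples]\label{lem:D}
\begin{enumerate}[(i)]
\item For the nearest-neighbor model, $\eta\to0$ as $d\to\infty$, and \eqref{stable} holds with $\alpha=2$.
\item Let $D(x)$ be proportional to $(|x/L|\vee1)^{-d-a}$ for $x\ne0$, where $a>0$ and $d>1500(a\wedge2)$. Then $\eta\to0$ as $L\to\infty$. If $a\neq2$, then \eqref{stable} holds with $\alpha=a\wedge2$.
\end{enumerate}
\end{lemma}
The proof is in Appendix \ref{app}. Part (ii) provides examples in every dimension $d\ge1$.

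\subsection{The cluster-size distribution}

\begin{theorem}[Cluster-size distribution]\label{thm:size}
There is an absolute constant $\eta_0>0$ such that the following holds if $\eta\le\eta_0$. There are continuous functions $A>0$ and $\zeta\ge0$ on $(0,\lambda_c]$ such that, for every $\eps\in(0,1/2)$,
\begin{equation}\label{main}
 \PP_\lambda(|\Cl|=n)=A(\lambda)\,n^{-3/2}e^{-\zeta(\lambda)n}\big(1+O(n^{-\eps})\big)
\end{equation}
for all $n\ge1$ and $\lambda\in(0,\lambda_c]$. The constant in the error term depends on $\eps$ only. Moreover, $\sqrt{2\pi}\,\lambda A(\lambda)=1+O(\eta)$, $\zeta(\lambda)>0$ for $\lambda<\lambda_c$, and
\begin{equation}\label{zeta}
 \zeta(\lambda)\sim\frac{\pi A(\lambda_c)^2}{(\EE_\lambda|\Cl|)^2}\qquad\text{as }\lambda\uparrow\lambda_c.
\end{equation}
\end{theorem}

Since \eqref{main} is uniform, it also gives the scaling function below the critical point. If $\lambda_n\uparrow\lambda_c$ and $n/(\EE_{\lambda_n}|\Cl|)^2\to t$, then $\PP_{\lambda_n}(|\Cl|=n)/\PP_{\lambda_c}(|\Cl|=n)\to\exp\{-\pi A(\lambda_c)^2t\}$.

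\subsection{Weak convergence of a typical vertex}
Sample $\Cl$ conditionally on $|\Cl|=n$, and let $Y_n$ be a uniformly chosen vertex of $\Cl$.

\begin{theorem}[Limit law of a typical vertex]\label{thm:law}
Let $\eta\le\eta_0$, let $D$ have the lattice symmetries and satisfy \eqref{stable}, and let $0<\lambda<\lambda_c$. There is a constant $\kappa=v_\alpha(1+O(\eta))>0$ such that, for all $k\in\mathbb R^d$,
\begin{equation}
 \lim_{n\to\infty}\EE\exp\big\{ik\cdot Y_n/n^{1/(2\alpha)}\big\}
 =\int_0^\infty te^{-t^2/2}\,e^{-\kappa t|k|^\alpha}\dd t .
\end{equation}
\end{theorem}

The limit is the position of a Brownian motion, or of an $\alpha$-stable motion if $\alpha<2$, at an independent Rayleigh time. For $\alpha=2$ this is the mean measure of integrated super-Brownian excursion.

\subsection{Mean-square radius}

\begin{theorem}[Mean-square radius]\label{thm:radius}
Under the assumptions of Theorem \ref{thm:law}, with $\alpha=2$,
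\begin{equation}
 \EE|Y_n|^2\sim d\kappa\sqrt{2\pi n}\qquad\text{as }n\to\infty.
\end{equation}
\end{theorem}

\subsection{Discussion and related work}
For nearest-neighbor percolation, Kunz and Souillard \cite{KS} proved that $-n^{-1}\log\PP(|\Cl|=n)$ converges. The limit is positive throughout the subcritical phase \cite{AN,AB}; see \cite[Chapter 6]{G}. The correction to this exponential decay has long been predicted to be a power of $n$. The power should not depend on the subcritical parameter, and it should be the one of lattice animals, or branched polymers \cite{St,LI,HL}. Above dimension $8$ the predictions are $n^{-3/2}$ for the correction and $n^{1/4}$ for the radius. Theorems \ref{thm:size} and \ref{thm:radius} prove both in sufficiently high dimension. We know of no earlier determination of either exponent at a fixed subcritical parameter on $\Zd$, for any $d\ge2$.

The closest bounds are those of Chatterjee, Hanson and Sosoe \cite{CHS} and Hutchcroft \cite{Hu}. In high dimension they place $\PP_p(|\Cl|\ge n)$ between two expressions of the form $n^{-1/2}\exp\{-c(p_c-p)^2n\}$, with different constants $c$. At fixed $p$ the two sides differ by an exponential factor.

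At the critical point, \eqref{main} and the analogue of Theorem \ref{thm:law} are due to Hara and Slade \cite{HS00} for the nearest-neighbor model. They use a double lace expansion with $|z|\le1$. See \cite{BH} for recent scaling limits of critical clusters. For lattice trees the corresponding results are in \cite{HS92b,DS}, and the generating functions of lattice animals are studied in \cite{HS90b}. Those results do not apply to percolation clusters, whose weight contains a perimeter factor that makes different parts of the cluster attract each other.

Our strategy is the one that Heydenreich \cite{H} uses for long-range self-avoiding walk. The lace expansion isolates the leading singularity of a generating function. One fractional derivative, in the size, bounds the coefficients of the remainder. Another, in space, shows that the stable exponent of $D$ survives the interaction. These two devices go back to Hara and Slade \cite{HS92a} and to Chen and Sakai \cite{CS09}, respectively. Our expansions are variants of those in \cite{HS90a,HS00}, and the bootstrap with second differences follows \cite{BCHSS}.

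Two further ingredients make the strategy work for $z>1$. The first is a BK inequality for the tilted measure (Lemma \ref{lem:BK}), in the spirit of the tree-graph bounds of \cite{AN}. The second is a single estimate for all diagrams in which every line lies on a short cycle (Lemma \ref{lem:finner}). This estimate is wasteful, and we do not reach the predicted range $d>8$. Nor do we prove convergence of the whole cluster as a random measure.

\section{The size of the cluster: Proof of Theorem \ref{thm:size}}
In this section $C$, $c$ and the constants in $O(\cdot)$ are absolute, except that they may depend on $\eps$ when it appears. We fix $\lambda<\lambda_c$ and often omit $\lambda$ and $z$ from the notation.

\subsection{Overview of proof}
Let $\delta$ be the indicator of the origin, and put
\[
 \gamma=\lambda g,\qquad \ta=J*\tau,\qquad X=\sum_x\ta(x)=z\gamma'(z).
\]
For a power series $f=\sum_nf_nz^n$ let $\nA f=\sum_n|f_n|z_*^n$ and $\nE f=\sum_nn^\eps|f_n|z_*^n$.

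\begin{prop}[Lace expansion]\label{prop:lace}
Let $\eta\le\eta_0$. Then $1<z_*<\infty$, $\nA\gamma\le2$, and $X\to\infty$ as $z\uparrow z_*$. There are power series $\Pi(x)$ and $W(x)$ in $z$, without constant term and with the symmetries of $D$, such that for $1\le z<z_*$
\begin{equation}\label{two}
 \tau=\Pi+\Pi*J*\tau,\qquad z\,\partial_z\Pi(x)=(1+X)\,W(x).
\end{equation}
They satisfy the following bounds.
\begin{enumerate}[(i)]
\item $\sum_x\nA{\lambda\Pi(x)-\gamma\delta(x)}+\sum_x\nA{\lambda W(x)-\gamma\delta(x)}\le C\eta$.
\item $\sum_x[1-\cos(k\cdot x)]\,\nA{\lambda\Pi(x)}\le C\eta\,[1-\hat D(k)]$ for all $k$.
\item $\sum_x\nE{\lambda W(x)}\le C\nE\gamma$ for $0<\eps<1$.
\item If \eqref{stable} holds, $0<s<\alpha$ and $s\le1$, then $\sum_x|x|^{2s}\nA{\Pi(x)}<\infty$.
\end{enumerate}
\end{prop}

The proof occupies Sections \ref{sec:exp}--\ref{sec:boot}. Define
\[
 h=\lambda\sum_x\Pi(x),\qquad V=\lambda\sum_xW(x),\qquad F=1-h.
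\]
Summing \eqref{two} over $x$ gives $X=h(1+X)$ and $zh'=(1+X)V$. Hence
\begin{equation}\label{ode}
 1+X=\frac1F,\qquad z\,\partial_z(F^2)=-2V.
\end{equation}
By analyticity these identities hold for $|z|<z_*$, and $F$ vanishes at $z_*$.

We now regard these series as functions of $w=z/z_*$, with $|w|\le1$. Let $U(w)=V(w)/w$ and $V_*=V(1)$. Integrating \eqref{ode} along the segment from $1$ to $w$ gives
\begin{equation}\label{Q}
 F(w)^2=(1-w)\,Q(w),\qquad Q(w)=2\int_0^1U(1-t+tw)\dd t,\qquad Q(1)=2V_*.
\end{equation}
Write
\begin{equation}\label{theta}
 1+X(w)=\frac1{\sqrt{2V_*(1-w)}}+\Theta(w),\qquad\Theta(w)=\sum_{n\ge0}\theta_nw^n .
\end{equation}
The next two lemmas are proved in Section \ref{sec:err}.

\begin{lemma}\label{lem:Q}
We have $V_*=1+O(\eta)$, and $|Q(w)|\ge c$ for $|w|\le1$.
\end{lemma}

\begin{lemma}\label{lem:err}
For $0<\eps<1/2$ we have $|Q(w)-Q(1)|\le C|1-w|^\eps$ for $|w|\le1$, and $|\theta_n|\le Cn^{-1/2-\eps}$ for $n\ge1$.
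\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:size} subject to Proposition \ref{prop:lace} and Lemmas \ref{lem:Q} and \ref{lem:err}]
The coefficient of $w^n$ in $(1-w)^{-1/2}$ is $(\pi n)^{-1/2}(1+O(1/n))$. By \eqref{theta}, the coefficient of $w^n$ in $X$ is therefore
\begin{equation}\label{Xn}
 X_n=\lambda n\,\PP_\lambda(|\Cl|=n)\,z_*^n=(2\pi V_*n)^{-1/2}\big(1+O(n^{-\eps})\big).
\end{equation}
This is \eqref{main} for $\lambda<\lambda_c$, with $\zeta=\log z_*$ and $A=\lambda^{-1}(2\pi V_*)^{-1/2}$. Also $\lambda\le\nA\gamma\le2$, so $\lambda_c\le2$.

Each $\PP_\lambda(|\Cl|=n)$ is positive and continuous in $\lambda>0$; see \eqref{PH} below. On $[\lambda_0,\lambda_c)$, with $\lambda_0>0$, the amplitude $A$ is bounded above and below. Thus \eqref{main} exhibits first $\zeta$, and then $A$, as a uniform limit of uniformly continuous functions. Both extend continuously to $\lambda_c$, and \eqref{main} extends with them.

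Finally, \eqref{ode} and \eqref{Q} at $z=1$ give
\[
 (1+\lambda\EE_\lambda|\Cl|)^{-2}=(1-e^{-\zeta})\,Q(e^{-\zeta}).
\]
As $\lambda\uparrow\lambda_c$ the left side vanishes, so $\zeta\to0$ by Lemma \ref{lem:Q}. Then $Q(e^{-\zeta})\sim2V_*$ by Lemma \ref{lem:err}. Since $(2V_*\lambda^2)^{-1}=\pi A^2$, this proves \eqref{zeta}.
\end{proof}

\subsection{The two expansions}\label{sec:exp}
Throughout, $1\le z<z_*$. An \emph{animal} $H$ is a finite connected graph of sites and bonds, with $|H|$ vertices. For any $v\in H$,
\begin{equation}\label{PH}
 P(H):=\PP(\Cl(v)=H)=\prod_{b\text{ in }H}J(b)\prod_{b\text{ meets }H}(1+J(b))^{-1},
\end{equation}
where $J(\{x,y\})=J(y-x)$. Let $P^S(H)$ be the same probability after the sites of $S$ have been deleted; it is zero if $H$ meets $S$. If $H$ consists of disjoint animals $H'$ and $H''$ joined by one bond $b$, then
\begin{equation}\label{fact}
 P(H)=P(H')\,J(b)\,P^{H'}(H'').
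\end{equation}

A \emph{bridge} of $H$ is a bond whose removal disconnects $H$. For $v,x\in H$, the bridges that separate $v$ from $x$ are linearly ordered. Their removal cuts $H$ into \emph{sausages} $S_1,\dots,S_m$, with $v\in S_1$ and $x\in S_m$.

\paragraph{The first expansion.}
An \emph{obstacle} is a pair $O=(O_1,O_2)$ of finite sets of sites. We say that $S$ meets $O$ if it meets $O_1\cup O_2$, and write $O\setminus S=(O_1\setminus S,O_2\setminus S)$. Let $K$ be the component of $v$ in $H\setminus O_1$, which is empty if $v\in O_1$. Define
\[
 Z^O(H,v,x)=z^{|K|}\,\mathbf 1\{x\in K,\ K\cap O_2=\varnothing\},
\]
\begin{equation}\label{tauO}
 \tau^O(v,x)=\sum_{H\ni v,x}P(H)\,Z^O(H,v,x)
 =\sum_{\substack{K\ni v,x\\K\cap O_2=\varnothing}}P^{O_1}(K)\,z^{|K|}.
\end{equation}
Since $z\ge1$, we have $0\le\tau^O(v,x)\le\tau(x-v)$. Put
\[
 \Delta^O(H,v,x)=Z^{O\setminus S_m}(H,v,x)-Z^O(H,v,x).
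\]
This vanishes unless the last sausage $S_m$ meets $O$.

\begin{lemma}\label{lem:step}
For every obstacle $O$,
\[
 \tau^O(v,x)=\tau(x-v)-\sum_{H\ni v,x}P(H)\Delta^O(H,v,x)
 -\sum_{u,v'}\sum_{H\ni v,u}P(H)\Delta^O(H,v,u)\,J(v'-u)\,\tau^{(H,\varnothing)}(v',x).
\]
\end{lemma}
\begin{proof}
Fix $H\ni v,x$. Let $H_{\le i}$ consist of the first $i$ sausages and the bridges between them. Let $u_i\in S_i$ be the endpoint of the $i$th bridge, with $u_m=x$. The sausages of $H_{\le i}$ from $v$ to $u_i$ are $S_1,\dots,S_i$. With $Z_0=1$ and $Z_i=Z^O(H_{\le i},v,u_i)$, we therefore have $\Delta^O(H_{\le i},v,u_i)=Z_{i-1}z^{|S_i|}-Z_i$. Telescoping gives
\[
 z^{|H|}-Z^O(H,v,x)=\sum_{i=1}^m\Delta^O(H_{\le i},v,u_i)\,z^{|H|-|H_{\le i}|}.
\]
Multiply by $P(H)$ and sum over $H$. The term $i=m$ gives the first sum in the lemma. For $i<m$, apply \eqref{fact} at the $i$th bridge and use \eqref{tauO}.
\end{proof}

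We iterate Lemma \ref{lem:step}, keeping the two terms of each $\Delta$ apart. A \emph{chain} from $v$ with obstacle $O$ is a sequence $(H_i,v_i,u_i,\sigma_i)_{i=0}^N$, where $v_0=v$, $H_i$ is an animal containing $v_i$ and $u_i$, and $\sigma_i=\pm1$. Put $O^0=O$ and $O^i=(H_{i-1},\varnothing)$ for $i\ge1$. We require two conditions for each $i$:
\begin{itemize}
\item the last sausage $S$ of $H_i$, from $v_i$ to $u_i$, meets $O^i$;
\item $Z^{O^i\setminus S}(H_i,v_i,u_i)\neq0$ if $\sigma_i=1$, and $Z^{O^i}(H_i,v_i,u_i)\ne0$ if $\sigma_i=-1$.
\end{itemize}
Let $K_i\subset H_i$ be the component that occurs in this nonzero term. The chain ends at $u_N$, and its weight is
\begin{equation}\label{weight}
 (-1)^N\prod_{i=1}^NJ(v_i-u_{i-1})\prod_{i=0}^N\sigma_iP(H_i)\,z^{|K_i|}.
\end{equation}
Let $\Pi^O_M(v,x)$ be the total weight of the chains from $v$ that end at $x$ and have at most $M$ animals. Applying Lemma \ref{lem:step} $M$ times gives
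\begin{equation}\label{iter}
 \tau^O(v,\cdot)=\tau(\cdot-v)-\Pi^O_M(v,\cdot)-\Pi^O_M(v,\cdot)*J*\tau+R_M .
\end{equation}
Here $\sum_x|R_M(x)|$ is at most $X$ times the total absolute weight of the chains with exactly $M$ animals, because $0\le\tau-\tau^{(H,\varnothing)}\le\tau$.

A \emph{main chain} is a chain from $0$ with obstacle $(\{0\},\varnothing)$. In a main chain no bridge of $H_0$ separates $0$ from $u_0$, $\sigma_0=1$, and $K_0=H_0$. We define $\Pi(x)$ as the total weight of the main chains that end at $x$. For this obstacle $\tau^O(0,\cdot)=0$. So \eqref{iter} proves the first identity in \eqref{two} whenever the weights of main chains are absolutely summable.

\paragraph{The second expansion.}
Applying $z\partial_z$ to \eqref{weight} amounts to choosing an index $j$ and a vertex $y\in K_j$. For a main chain put $H_{-1}=\{0\}$ and $H_{N+1}=\varnothing$. Call a bridge of $H_j$ \emph{free} if the part of $H_j$ beyond it, seen from $v_j$, does not contain $u_j$ and is disjoint from $H_{j-1}\cup H_{j+1}$. Call $(j,y)$ \emph{terminal} if no free bridge separates $y$ from $v_j$.

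Suppose that $(j,y)$ is not terminal. Let $\{a,a'\}$ be the first free bridge on the way from $v_j$ to $y$, and let $H''\ni a',y$ be the part beyond it. Remove the bridge and $H''$ from $H_j$. The removed part meets neither of the neighboring animals, and the bridges between $v_j$ and $u_j$ are unchanged. So the result is again a main chain. In it $K_j$ has lost exactly $H''$, and the other $K_i$ are unchanged. Moreover $a\in K_j$. Each earlier bridge is free after the removal if and only if it was free before, so $(j,a)$ is terminal.

Conversely, take a main chain with a terminal $(j,a)$, a site $a'$, an animal $H''\ni a'$ disjoint from $H_{j-1}\cup H_j\cup H_{j+1}$, and $y\in H''$. Attaching $H''$ by the bond $\{a,a'\}$ reverses the operation. By \eqref{fact} and \eqref{tauO}, we obtain
\begin{equation}\label{second}
 z\,\partial_z\Pi(x)=\sum(\text{weight})\Big[1+\sum_{a',y}J(a'-a)\,\tau^{O}(a',y)\Big],
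 \qquad O=(H_j,\,H_{j-1}\cup H_{j+1}).
\end{equation}
The outer sum runs over main chains ending at $x$, with a terminal $(j,a)$.

A \emph{forked chain} consists of a main chain with a terminal $(j,a)$ and, optionally, a \emph{side chain} from some site $a'$ with the obstacle $O$ of \eqref{second}. Its weight is that of the main chain, multiplied by $-J(a'-a)$ and by the weight of the side chain if there is one. Its endpoint is that of the main chain. We define $W(x)$ as the total weight of the forked chains that end at $x$.

By \eqref{iter}, the square bracket in \eqref{second} equals
\[
 (1+X)\Big[1-\sum_{a',y}J(a'-a)\,\Pi_M^O(a',y)\Big]+\sum_{a',y}J(a'-a)R_M(y).
\]
Letting $M\to\infty$ proves the second identity in \eqref{two}, provided that the weights of forked chains are absolutely summable for all $z\in[1,z_*)$. Every main chain is a forked chain, with $(j,a)=(0,0)$ and no side chain. It therefore suffices to bound forked chains.

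\subsection{Bounding the lace expansion coefficients}
The BK inequality \cite{BK} states that the probability that finitely many increasing events occur on disjoint finite sets of bonds is at most the product of their probabilities. We first extend it to the tilted measure.

Let $\Gamma$ be a finite connected multigraph without loops, whose vertices are placed at distinct sites. Write $x_e$ for the displacement along the edge $e$. We say that $\Gamma$ is \emph{realized} if the endpoints of its edges are joined by pairwise bond-disjoint open paths. In the next lemma $\Cl$ is the cluster containing $\Gamma$, and $g_\eps=\EE[|\Cl|^\eps z^{|\Cl|}]$.

\begin{lemma}[Tilted BK inequality]\label{lem:BK}
For $z\ge1$,
\begin{equation}\label{BK}
 \EE\big[z^{|\Cl|};\ \Gamma\text{ is realized}\big]\le g\prod_e\ta(x_e).
\end{equation}
If a factor $|\Cl|^\eps$ with $0<\eps<1$ is inserted on the left, and $\Gamma$ has $m$ vertices, the bound becomes
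\begin{equation}\label{BKeps}
 g_\eps\Big(m\prod_e\ta(x_e)+\sum_e(\ta*\ta)(x_e)\prod_{e'\ne e}\ta(x_{e'})\Big).
\end{equation}
\end{lemma}
\begin{proof}
Choose the paths by some rule, and let $T$ be their union. Choose a spanning forest of $\Cl$, bond-disjoint from $T$, in which each tree $T_y$ contains exactly one vertex $y$ of $T$. Fix a root $o$ of $\Gamma$, and orient the edges so that every other vertex has an incoming edge. Every vertex $y\ne o$ of $T$ is then a non-initial vertex of one of the paths. Allot $T_y$ to such a path.

A set $I\subset\Cl$ splits into $I_0=I\cap T_o$ and the sets $I_e$ of its points in the trees allotted to $e$. Suppose that $e$ runs from $a_e$ to $b_e$, and that the first step of its path leads to $y_e$. If $|T_o|\ge n$, the following events occur disjointly:
\[
 \{I_0\subset\Cl(o),\ |\Cl(o)|\ge n\},\qquad
 \{\{a_e,y_e\}\text{ is open}\},\qquad
 \{I_e\cup\{b_e\}\subset\Cl(y_e)\},
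\]
where $e$ ranges over all edges. Now write $z^{|\Cl|}=\sum_{I\subset\Cl}(z-1)^{|I|}$, a sum of nonnegative terms. Apply the BK inequality, and sum freely over $I_0$, the $I_e$ and the $y_e$. A bond $b$ is open with probability at most $J(b)$, so
\[
 \EE\big[z^{|\Cl|};\ \Gamma\text{ is realized},\ |T_o|\ge n\big]
 \le\EE\big[z^{|\Cl|};\ |\Cl|\ge n\big]\prod_e\ta(x_e).
\]
The case $n=1$ is \eqref{BK}.

For \eqref{BKeps}, use $|\Cl|^\eps\le\sum_{y\in T}|T_y|^\eps$. Take $y$ as the root, after subdividing an edge if $y$ is not a vertex of $\Gamma$. Then multiply the last display by $n^\eps-(n-1)^\eps$, and sum over $n$ and $y$.
\end{proof}

Any $m+1$ points of a cluster are joined by one of the $(2m-3)!!$ labeled trivalent trees with $2m-1$ edges, some of which may be contracted. As in \cite{AN}, \eqref{BK} then gives $\EE[|\Cl|^mz^{|\Cl|}]\le g\,m!\,(2(1+X)^2)^m$. Consequently, for every $z\ge1$ with $X(z)<\infty$,
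\begin{equation}\label{tree}
 \log(z_*/z)\ge\tfrac12(1+X(z))^{-2}.
\end{equation}
In particular $z_*>1$, and if $z_*<\infty$ then $X\to\infty$ as $z\uparrow z_*$.

The next lemma replaces an animal by a graph of bounded size.

\begin{lemma}[Skeletons]\label{lem:skel}
Let $H$ be an animal with at most seven marked vertices. Then $H$ realizes a multigraph $\Gamma$ with at most $150$ edges, whose vertices include the marks, and with the following property. Every bridge of $\Gamma$ splits the marks into two nonempty sets, and some bridge of $H$ splits them in the same way.
\end{lemma}
\begin{proof}
Contract the $2$-edge-connected components of $H$ to obtain a tree, and consider the subtree spanned by the marks. Call a component \emph{essential} if it contains a mark or has degree at least three in the subtree. There are at most $12$ of them. Join consecutive essential components by paths that begin and end with bridges. These paths, at most $11$ in number, will be the bridges of $\Gamma$.

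Call the marks and the endpoints of these paths \emph{special}. There are at most $29$ special vertices. In each essential component, start from one of them and add the others one at a time. If the new vertex lies on the part already built, subdivide an edge there if necessary. Otherwise, Menger's theorem gives two bond-disjoint paths in the component from the new vertex to that part, which meet it only at their ends. Add both, and subdivide at their ends if necessary. Each step adds at most four edges and creates no bridge. In total there are at most $11+4\cdot29$ edges.
\end{proof}

\begin{lemma}[Graphs with short cycles]\label{lem:finner}
Consider a finite connected multigraph in which every edge lies on a cycle of length at most $500$. Attach a symmetric function $f_e\in\ell^1(\Zd)$ to each edge. Then
\[
 \Big|\sum\prod_ef_e(x_e)\Big|\le\prod_e\|\hat f_e\|_{500},
\]
where the sum is over all placements of the vertices in $\Zd$ with one given vertex at $0$.
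\end{lemma}
\begin{proof}
Orient the edges. By Fourier inversion the sum equals $\int\prod_e\hat f_e(k_e)\dd k$. The integral is over the compact group of divergence-free flows with values in $(\mathbb R/2\pi\mathbb Z)^d$, with normalized Haar measure. Choose a cycle of length at most $500$ through each edge. Around each chosen cycle add an independent uniform flow. This does not change the integral.

Now fix $k$ and integrate over the added flows. Each of these variables enters at most $500$ factors, and the argument of every factor is uniformly distributed. Finner's inequality \cite{F} states that $\EE\prod_e|\phi_e|\le\prod_e(\EE|\phi_e|^r)^{1/r}$ for functions $\phi_e$ of independent variables, if no variable enters more than $r$ of them. With $r=500$ this is the claim.
\end{proof}

We measure the size of a line by two quantities. Let $\beta=\|\hat\ta\|_{500}$. Let $\beta'$ be the least constant such that, for all $k$, the function $x\mapsto[1-\cos(k\cdot x)]\ta(x)$ has Fourier transform of $L^{500}$ norm at most $\beta'[1-\hat D(k)]$. We shall repeatedly use
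\begin{equation}\label{cos}
 1-\cos(t_1+\dots+t_m)\le m\sum_{i=1}^m(1-\cos t_i).
\end{equation}

Call a forked chain \emph{trivial} if it has a single animal and $u_0=a=0$. The trivial forked chains have total weight $g$, and they are exactly the main chains with $N=0$ and $u_0=0$. Let $\sum'$ denote summation over the nontrivial forked chains against their absolute weights. Write $x$ for the endpoint and $n$ for the power of $z$ in the weight.

\begin{lemma}[Diagrammatic bounds]\label{lem:diag}
There is an absolute constant $\beta_0>0$ such that, if $1\le z<z_*$ and $\beta\le\beta_0$, then
\begin{align}
 \textstyle\sum'1&\le C\beta g,\label{d1}\\
 \textstyle\sum'[1-\cos(k\cdot x)]&\le C\beta\beta'g\,[1-\hat D(k)],\label{d2}\\
 \textstyle\sum'n^\eps&\le Cg_\eps\qquad(0<\eps<1).\label{d3}
\end{align}
If $0<s\le1$ and $\ta^{(s)}(y)=|y|^s\ta(y)$ is summable, then also
\begin{equation}\label{d4}
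 \textstyle\sum'|x|^{2s}\le Cg\,\big\|\widehat{\ta^{(s)}}\big\|_{500}^2 .
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: marks and links.}
Fix a forked chain. In every animal of the main chain and of the side chain, mark $v_i$ and $u_i$. Choose a vertex $y_i$ of its last sausage that belongs to its obstacle. Mark $y_i$ both in this animal and in an animal of the obstacle that contains it. For the first animal of the main chain we have $y_0=v_0$, and there is no second copy.

Also mark $a$ in $H_j$. If some bridge separates $a$ from $v_j$, then the last such bridge is not free. Choose a vertex $a^*$ beyond it that equals $u_j$ or lies in $H_{j\pm1}$. Mark $a^*$ in $H_j$ and, if $a^*\neq u_j$, in that neighboring animal. No animal has more than seven marks.

Form the disjoint union of the animals, and add edges called \emph{links}. There is one \emph{step} for each factor $J$ in the weight, joining $u_{i-1}$ to $v_i$ or $a$ to $a'$. There is one \emph{contact} between the two copies of each vertex that was marked in two animals. We claim:
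\begin{quote}
Every link, and every bridge of an animal that separates two of its marks, lies on a cycle with at most three links.
\end{quote}

For consecutive animals of a chain, the step and the contact $y_i$ close a cycle. It runs from $v_i$ to $y_i$ in $H_i$, and from $u_{i-1}$ to $y_i$ in $H_{i-1}$. The first step and first contact of the side chain close a cycle too. It returns from the contact to $a$ either inside $H_j$, or through $H_{j\pm1}$ and one step of the main chain. A contact $a^*$ closes a cycle with the step between $H_j$ and $H_{j\pm1}$. This covers all links.

Consider a bridge that separates two of the marks $v_i,y_i,u_i,y_{i+1}$ of an animal, where $y_{i+1}$ is absent at the end of a chain. If it separates $v_i$ from $y_i$, or $u_i$ from $y_{i+1}$, it lies on one of the cycles just described. Otherwise it separates $u_i$ from both $v_i$ and $y_i$. That is impossible, because $y_i$ is in the last sausage.

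Any remaining bridge has these marks on one side. The other side contains $a$, $a^*$ or the first contact of the side chain. If it contains $a$, then it contains $a^*$ as well, by the choice of $a^*$. If it contains $a^*$, then $a^*$ is a contact, and its cycle passes through the bridge. If it contains neither, then the first cycle of the side chain passes through the bridge. This proves the claim.

\emph{Step 2: diagrams.}
Replace each animal by a skeleton from Lemma \ref{lem:skel}, and keep the links. We call the resulting multigraph the \emph{diagram}. An edge of a skeleton that is not one of its bridges lies on a cycle within that skeleton.

For a link, take the cycle given by the claim. For a bridge of a skeleton, take the cycle through a bridge of the animal that splits the marks in the same way. Replace each portion of this cycle inside an animal by a self-avoiding path in the skeleton between the same marks. We obtain a closed walk of length at most $453$ that uses the given edge exactly once. Thus every edge of the diagram lies on a cycle of length at most $453$. Lemma \ref{lem:finner} applies, even after one edge has been subdivided.

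\emph{Step 3: summation.}
Suppose that there are $r$ animals in all, and hence $r-1$ steps. There are at most $C^r$ choices for the signs, the indices $N$ and $j$, and the abstract diagram with its marks. Fix these choices and the positions of the vertices.

Bound $z^{|K_i|}$ by $z^{|H_i|}$, and sum over each animal using \eqref{BK}. This gives a factor $g$ for each animal and $\ta$ for each edge of a skeleton. Since $gJ\le\ta$, we may combine $r-1$ of the factors $g$ with the steps. One factor $g$ is left. Every contact now carries the function $\delta$, with $\hat\delta=1$. Every other edge, which we call a \emph{line}, carries $\ta$.

A nontrivial forked chain has at least $(r-1)\vee1$ lines. So Lemma \ref{lem:finner} bounds $\sum'1$ by $g\sum_{r\ge1}C^r\beta^{(r-1)\vee1}$, which proves \eqref{d1}.

For \eqref{d2}, write $x$ as the sum of the displacements along a path in the diagram, and apply \eqref{cos}. This puts the weight $1-\cos(k\cdot x_e)$ on one line, at the cost of a factor $Cr^2$. If the diagram has only one line, then all other edges of a cycle through it are contacts. In that case $x_e=0$ and the term vanishes. Otherwise at least $(r-2)\vee1$ unweighted lines remain, and \eqref{d2} follows.

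For \eqref{d3}, use $n^\eps\le\sum_i|H_i|^\eps$ and apply \eqref{BKeps} to one animal. This replaces the leftover factor $g$ by $g_\eps$ and subdivides at most one line.

For \eqref{d4}, note that the diagram has no bridge. It therefore contains two edge-disjoint paths from the mark $0$ to the mark $x$. Subadditivity of $|\cdot|^s$ along each of them gives $|x|^{2s}\le\sum_{e\ne e'}|x_e|^s|x_{e'}|^s$, where $e$ and $e'$ are lines. Thus two lines carry $\ta^{(s)}$, and at least $r-3$ others carry $\ta$.
\end{proof}

\subsection{Convergence of the expansions}\label{sec:boot}
We verify the hypothesis of Lemma \ref{lem:diag} by a bootstrap argument.

\begin{lemma}[Improvement]\label{lem:improve}
There is an absolute constant $C_1$ such that the following holds for all sufficiently small $\beta_0$. If $\eta\le1$, $1\le z<z_*$, $\beta\le\beta_0$ and $\beta'\le\beta_0^{-1/2}$, then $\gamma\le2$, $\beta\le16\eta$ and $\beta'\le C_1$.
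\end{lemma}
\begin{proof}
By \eqref{d1}, the first identity in \eqref{two} holds. Put $\pi=\Pi/g$ and $B=J*\Pi=\gamma D*\pi$. By \eqref{d1} and \eqref{d2},
\[
 \sum_x|\pi(x)-\delta(x)|\le C\beta_0\le\tfrac12,\qquad
 \sum_x[1-\cos(k\cdot x)]\,|\pi(x)|\le C\beta_0^{1/2}[1-\hat D(k)].
\]
The expansion reads $(1+\hat\ta)(1-\hat B)=1$. At $k=0$ it shows that $h=\hat B(0)=X/(1+X)<1$. As $h\ge\gamma/2$, we get $\gamma\le2$. Since $1-\hat D\le2$,
\begin{align*}
 1-\hat B(k)&=1-h+h[1-\hat D(k)]+\gamma\hat D(k)\sum_x[1-\cos(k\cdot x)]\,\pi(x)\\
 &\ge\big(\tfrac12-C\beta_0^{1/2}\big)[1-\hat D(k)]\ \ge\ \tfrac14[1-\hat D(k)].
\end{align*}
Together with $|\hat B|\le4|\hat D|$ this gives $\beta\le16\eta$. It also shows that $G=1/(1-\hat B)$ satisfies $\|G\|_{1500}\le4(1+\eta)\le8$.

Fix $k$, and write $G_\pm(l)=G(l\pm k)$. The Fourier transform of $[1-\cos(k\cdot x)]\ta(x)$ is $G-\frac12(G_++G_-)$. We have $1/G_\pm=1/G+b_1\pm b_2$, where
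\[
 b_1(l)=\sum_x[1-\cos(k\cdot x)]\cos(l\cdot x)B(x),\qquad
 b_2(l)=\sum_x\sin(k\cdot x)\sin(l\cdot x)B(x).
\]
Hence $G-G_\pm=GG_\pm(b_1\pm b_2)$ and $G_+-G_-=-2b_2G_+G_-$, so that
\[
 G-\tfrac12(G_++G_-)=\tfrac12b_1\,G\,(G_++G_-)-b_2^2\,G\,G_+G_- .
\]
By \eqref{cos}, $\sum_x[1-\cos(k\cdot x)]|B(x)|\le C[1-\hat D(k)]$. So $|b_1|\le C[1-\hat D(k)]$. By Cauchy--Schwarz and $\sin^2\le2(1-\cos)$, also $b_2^2\le C[1-\hat D(k)]$. H\"older's inequality now gives $\beta'\le C_1$.
\end{proof}

\begin{lemma}[Continuity]\label{lem:cont}
Fix $\lambda<\lambda_c$. Consider the path of parameters that runs along $(\lambda',1)$ for $0<\lambda'\le\lambda$, and then along $(\lambda,z)$ for $1\le z<z_*$. On this path $\beta$ and $\beta'$ are finite and continuous, and they tend to $0$ as $\lambda'\downarrow0$.
\end{lemma}
\begin{proof}
Define the norm
\[
 \|f\|_\circ=\sum_x|f(x)|+\sup_{k:\hat D(k)\ne1}\frac{\sum_x[1-\cos(k\cdot x)]\,|f(x)|}{1-\hat D(k)}.
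\]
Convolution with $D$ is bounded in this norm, by \eqref{cos}. It therefore suffices to show that $\tau$ is continuous in it, and bounded as $\lambda'\downarrow0$. Write $\tau=\sum_nz^n\tau_n$, with $\tau_n(x)=\PP(x\in\Cl,\,|\Cl|=n)$.

If $|\Cl|=n$, then by \eqref{cos} the sum $\sum_{x\in\Cl}[1-\cos(k\cdot x)]$ is at most $n^2$ times the sum of $1-\cos(k\cdot y)$ over the open bonds $\{u,u+y\}$ of $\Cl$. Closing such a bond divides the probability by $J(y)$. For one of its two orientations, this leaves $u\in\Cl$ and $|\Cl\cup\Cl(u+y)|=n$. Given $\Cl$, the size of $\Cl(u+y)\setminus\Cl$ is dominated by that of an independent copy $\Cl'$ of $\Cl$. Summing over $u$ and $y$ yields
\[
 \|\tau_n\|_\circ\le(1+\lambda)\,n^3\,\PP_\lambda(|\Cl|+|\Cl'|\ge n)\le(1+\lambda)\,n^3g(\bar z)^2\bar z^{-n}
\]
for every $\bar z\in(1,z_*)$. By monotonicity the same bound holds for all $\lambda'\le\lambda$. So the series for $\tau$ converges in norm, uniformly on every initial part of the path.

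Finally, \eqref{PH} gives $|\partial_{\lambda'}\log P(H)|\le n^2/\lambda'+n$ if $|H|=n$. Hence each $\tau_n$ is continuous in $\lambda'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lace}]
Choose $\beta_0$ so small that $C_1<\beta_0^{-1/2}$, and then take $\eta_0<\beta_0/16$. By Lemma \ref{lem:improve}, the continuous function $\max\{\beta/\beta_0,\beta'\beta_0^{1/2}\}$ never takes the value $1$ on the path of Lemma \ref{lem:cont}. It starts below $1$, so it stays below $1$. Thus
\[
 \gamma\le2,\qquad\beta\le16\eta,\qquad\beta'\le C_1\qquad\text{for all }z\in[1,z_*).
\]
Since $\gamma\ge\lambda z\,\PP(|\Cl|=1)$, we have $z_*<\infty$. The other statements about $z_*$ and $X$ follow from \eqref{tree}.

By \eqref{d1} the weights are absolutely summable, so \eqref{two} holds. Letting $z\uparrow z_*$ in \eqref{d1}--\eqref{d3} gives (i)--(iii), by monotone convergence.

For (iv) we use the spatial fractional derivative
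\[
 |y|^s=c_{d,s}\int_{\mathbb R^d}\frac{1-\cos(k\cdot y)}{|k|^{d+s}}\dd k .
\]
By \eqref{stable}, the integral $I=c_{d,s}\int[1-\hat D(k)]\,|k|^{-d-s}\dd k$ is finite for $0<s<\alpha$. So $\ta^{(s)}$ is summable, because $\|\ta\|_\circ<\infty$. Its Fourier transform has $L^{500}$ norm at most $\beta'I\le C_1I$, uniformly in $z$. Now (iv) follows from \eqref{d4}.
\end{proof}

\subsection{Error bounds}\label{sec:err}
We return to the variable $w=z/z_*$.

\begin{proof}[Proof of Lemma \ref{lem:Q}]
By Proposition \ref{prop:lace}(i), $h$ and $V$ are within $C\eta$ of $\gamma$ in the norm $\nA\cdot$. Since $h(1)=1$, both $V_*$ and $\gamma(1)$ are $1+O(\eta)$. Also $|U|\le3$, so \eqref{Q} gives $|F|\le3|1-w|^{1/2}$. As $V=1-F+O(\eta)$, we obtain
\[
 U(w)=1+O\big(|1-w|^{1/2}+\eta\big)\qquad\text{for }|1-w|\le\tfrac12 .
\]
Hence there is an absolute constant $r_0>0$ such that $|Q-2|\le1$ for $|1-w|\le r_0$, if $\eta_0$ is small.

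For the rest of the disc we need a lower bound on the first coefficient $\gamma_1=\lambda z_*\PP(|\Cl|=1)$ of $\gamma$. Explore the clusters of the open neighbors of $0$ one after another, each in the graph that remains. Each has a size dominated by $|\Cl|$. So for $z\ge1$,
\[
 g(z)\le z\prod_y\frac{1+J(y)g(z)}{1+J(y)}\le z\,\PP(|\Cl|=1)\,e^{\lambda g(z)}.
\]
Letting $z\uparrow z_*$ gives $\gamma_1\ge\gamma(1)e^{-\gamma(1)}\ge1/4$. All coefficients of $\gamma$ are nonnegative, and therefore
\[
 \operatorname{Re}F(w)=\operatorname{Re}\big(h(1)-h(w)\big)\ge\tfrac14(1-\operatorname{Re}w)-C\eta\ge\tfrac18|1-w|^2-C\eta .
\]
For $|1-w|\ge r_0$ and small $\eta_0$ this is at least $r_0^2/16$. Since $|Q|\ge|F|^2/2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:err}]
By Lemma \ref{lem:Q}, $w\gamma'(w)=X(w)\le C(1-w)^{-1/2}$ on $[0,1)$. As $\gamma'$ is increasing, the same bound holds for $\gamma'$ itself. We convert this into a fractional moment. The beta integral gives
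\[
 n^\eps\le C\int_0^1nw^{n-1}(1-w)^{-\eps}\dd w .
\]
Hence, for $\eps<1/2$,
\[
 \nE\gamma\le C\int_0^1\gamma'(w)\,(1-w)^{-\eps}\dd w\le C .
\]
By Proposition \ref{prop:lace}(iii), $\nE V\le C$ as well.

On the closed disc $|1-w^n|\le2n^\eps|1-w|^\eps$. So $|U(w)-U(1)|\le C|1-w|^\eps$, and by \eqref{Q} the same holds for $Q$. Differentiating $F^2=(1-w)Q$ gives $(1-w)Q'=Q-2U$. Therefore $|Q'|\le C|1-w|^{\eps-1}$.

Since $Q$ has no zeros on the disc, it has a square root that is positive on $[0,1]$, and $F=(1-w)^{1/2}Q^{1/2}$. Thus
\[
 \Theta(w)=(1-w)^{-1/2}\big(Q(w)^{-1/2}-Q(1)^{-1/2}\big).
\]
The bounds above, together with $|Q|\ge c$, give $|\Theta'(w)|\le C|1-w|^{\eps-3/2}$. Cauchy's formula on the circle $|w|=e^{-1/n}$ now yields
\[
 n|\theta_n|\le C\int_{-\pi}^\pi\big(n^{-1}+|t|\big)^{\eps-3/2}\dd t\le Cn^{1/2-\eps}.\qedhere
\]
\end{proof}

\section{The limit law of a typical vertex: Proof of Theorem \ref{thm:law}}
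From now on constants may depend on $D$, $\lambda$ and $k$. Put
\[
 F_k=1-\lambda\hat D(k)\hat\Pi(k),\qquad V_k=\lambda\hat D(k)\hat W(k).
\]
By \eqref{two} and \eqref{ode}, and then by analyticity for all $|w|<1$,
\begin{equation}\label{Fk}
 1+\hat\ta(k)=\frac1{F_k},\qquad w\,\partial_w\hat\ta(k)=\frac{V_k}{F\,F_k^2}.
\end{equation}
By dominated convergence, $\nA{V_k-V}\to0$ as $k\to0$. Define
\[
 M=\begin{cases}h&\text{if }\alpha<2,\\[2pt]
 h+\dfrac{\lambda}{2dv_2}\displaystyle\sum_x|x|^2\,\Pi(x)&\text{if }\alpha=2,\end{cases}
 \qquad M_*=M(1),\qquad \kappa=\frac{v_\alpha M_*}{\sqrt{V_*}}.
\]

\begin{lemma}\label{lem:M}
As $k\to0$, $(F_k-F)/(1-\hat D(k))$ converges to $M$ in the norm $\nA\cdot$. Moreover $M_*=1+O(\eta)$.
\end{lemma}
\begin{proof}
We have
\[
 F_k-F=h\,[1-\hat D(k)]+\lambda\hat D(k)\sum_x[1-\cos(k\cdot x)]\,\Pi(x).
\]
If $\alpha<2$, choose $s\in(\alpha/2,\alpha)$ with $s\le1$. By Proposition \ref{prop:lace}(iv) and $1-\cos t\le2|t|^{2s}$, the last sum has norm $O(|k|^{2s})=o(1-\hat D(k))$.

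If $\alpha=2$, apply (iv) with $s=1$. By Taylor expansion, dominated convergence and symmetry, the sum divided by $|k|^2$ converges in norm to $(2d)^{-1}\sum_x|x|^2\Pi(x)$.

In both cases Proposition \ref{prop:lace}(ii) gives $\nA{M-h}\le C\eta$, and $h(1)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
We first show that $|F_k|\ge\frac12|F|$ on the closed disc, for all small $k$. Near $w=1$, the function $F=(1-w)^{1/2}Q^{1/2}$ has argument in $[-\pi/3,\pi/3]$. There $\operatorname{Re}(F_k-F)\ge0$ by Lemma \ref{lem:M}, so $\operatorname{Re}F_k\ge\frac12|F|$. Away from $w=1$, $|F|$ is bounded below and $F_k\to F$ uniformly.

Now fix $k$, and let $k_n=k/n^{1/(2\alpha)}$. The coefficient of $w^n$ in $\hat\ta(k_n)$ is
\[
 a_n=\hat D(k_n)\,X_n\,\EE e^{ik_n\cdot Y_n}.
\]
Apply Cauchy's formula to the second identity in \eqref{Fk}, with $w=e^{-\xi/n}$ and $\xi=1+iy$. This gives
\[
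 \sqrt n\,a_n=\frac1{2\pi}\int_{-\pi n}^{\pi n}e^\xi\,\frac{V_{k_n}(w)}{n^{3/2}F(w)F_{k_n}(w)^2}\dd y .
\]
We have $|F(w)|\ge c|1-w|^{1/2}\ge c(|\xi|/n)^{1/2}$, so the integrand is $O(|\xi|^{-3/2})$. For fixed $\xi$, by \eqref{Q} and Lemma \ref{lem:M},
\[
 \sqrt n\,F(w)\to\sqrt{2V_*\xi},\qquad
 \sqrt n\,F_{k_n}(w)\to\sqrt{2V_*\xi}+b,\qquad b=v_\alpha M_*|k|^\alpha .
\]
By dominated convergence,
\[
 \sqrt n\,a_n\to-\frac1{2\pi}\int_{-\infty}^\infty e^\xi\,\Phi'(\xi)\dd y,
 \qquad\Phi(\xi)=\frac1{\sqrt{2V_*\xi}+b}=\int_0^\infty e^{-bt-t\sqrt{2V_*\xi}}\dd t .
\]
For $a>0$, the function $e^{-a\sqrt\xi}$ is the Laplace transform of $a(4\pi u^3)^{-1/2}e^{-a^2/(4u)}$. So $-\Phi'$ is the Laplace transform of
\[
 u\mapsto\sqrt{\frac{V_*}{2\pi u}}\int_0^\infty t\,e^{-V_*t^2/(2u)-bt}\dd t .
\]
By Laplace inversion, the limit of $\sqrt n\,a_n$ is the value of this function at $u=1$. Divide by $\lim\sqrt n\,X_n=(2\pi V_*)^{-1/2}$ and replace $t$ by $t/\sqrt{V_*}$. This proves the theorem.
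\end{proof}

\section{The mean-square radius: Proof of Theorem \ref{thm:radius}}
\begin{proof}
By \eqref{stable} with $\alpha=2$, Fatou's lemma and symmetry, $\sum_x|x|^2D(x)=2dv_2$. For real $w\in(0,1)$, \eqref{Fk} gives
\[
 \sum_x[1-\cos(k\cdot x)]\,\ta(x)=\frac{F_k-F}{F\,F_k}.
\]
Divide by $|k|^2$ and let $k\to0$. By Lemma \ref{lem:M} and Fatou's lemma, $\ta$ has a finite second moment. Dominated convergence then gives
\begin{equation}\label{x2}
 \sum_x|x|^2\,\ta(x)=\frac{2dv_2\,M(w)}{(1-w)\,Q(w)}.
\end{equation}

By \eqref{Q}, $\nA Q\le2\nA V<\infty$. Wiener's lemma states that an absolutely convergent power series without zeros on the closed unit disc has an absolutely convergent reciprocal. So $\nA{M/Q}<\infty$ by Lemma \ref{lem:Q}. The coefficients of the right side of \eqref{x2} are the partial sums of those of $2dv_2M/Q$. They therefore converge to $dv_2M_*/V_*$.

Since $\ta=\lambda D*\tau$, the coefficient of $w^n$ on the left side is $X_n(\EE|Y_n|^2+2dv_2)$. With \eqref{Xn} we conclude that
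\[
 \EE|Y_n|^2\sim\frac{dv_2M_*}{V_*}\sqrt{2\pi V_*n}=d\kappa\sqrt{2\pi n}.\qedhere
\]
\end{proof}

\appendix
\section{Examples of step distributions}\label{app}
\begin{proof}[Proof of Lemma \ref{lem:D}]
(i) Here $\hat D(k)=d^{-1}\sum_i\cos k_i$, so \eqref{stable} holds with $v_2=1/(2d)$. The steps of a closed walk can be paired with their reversals. Hence
\[
 \|\hat D\|_{2m}^{2m}=D^{*2m}(0)\le(2m-1)!!\,(2d)^{-m}.
\]
For $d\ge6001$, $1-\hat D$ is the average of the corresponding functions of $6001$ coordinates, over all choices of these coordinates. By convexity, $\|(1-\hat D)^{-1}\|_{3000}$ is at most its value in dimension $6001$, which is finite. H\"older's inequality gives $\eta=O(d^{-1/2})$.

(ii) By \cite[Proposition 1.1]{CS08}, for large $L$ and $k\in[-\pi,\pi)^d$,
\[
 \sup_xD(x)\le c_1L^{-d},\qquad 1-\hat D(k)\ge c_2\big((L|k|)^{a\wedge2}\wedge1\big),
\]
where $c_1,c_2>0$ do not depend on $L$. Removing the mass at the origin, as we do, only multiplies both left sides by $1+O(L^{-d})$.

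The region $|k|\le1/L$ contributes $O(L^{-d})$ to $\eta^{1500}$, because $d>1500(a\wedge2)$. The rest contributes at most $c_2^{-1500}\|\hat D\|_2^2=O(L^{-d})$. For $a\ne2$, the relation $1-\hat D(k)\sim v|k|^{a\wedge2}$ with some $v>0$ is part of \cite[Lemma 1.1]{H}.
\end{proof}

\end{document}
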